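\documentclass[11pt,a4paper]{article}
\usepackage{amsmath, amssymb}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\qed}{\hfill \ensuremath{\square}}
\newcommand{\pf}{\noindent {\sl Proof}. \ }
\newcommand{\p}{\partial}
\newcommand{\Rbb}{\mathbb{R}}
\newcommand{\Bcal}{\mathcal{B}}
\newcommand{\Dcal}{\mathcal{D}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Jcal}{\mathcal{J}}
\newcommand{\Scal}{\mathcal{S}}
\newcommand{\Ge}{\epsilon}
\newcommand{\GO}{\Omega}
\newcommand{\GG}{\Gamma}
\newcommand{\GS}{\Sigma}
\newcommand{\mreg}{m_{\rm reg}}
\newcommand{\mzas}{m_{\rm ZAS}}
\newcommand{\av}[1]{\langle #1 \rangle}
\newcommand{\beq}{\begin{equation}}
\newcommand{\eeq}{\end{equation}}

\begin{document}

\title{The sharp lower bound for the mass in presence of zero area singularities}
\author{Claude}
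\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Schwarzschild metric of negative mass ends at a singularity of zero area. Bray and Jauregui assigned a mass to any finite collection of singularities of this kind and showed, assuming a conjecture in conformal geometry, that it is a lower bound for the ADM mass when the scalar curvature is nonnegative. Without that assumption the bound was known for one singularity in three dimensions. We prove it unconditionally, for any number of singularities and in every dimension $n\ge3$, and we determine the case of equality for regular singularities. A Kelvin transform turns the point at infinity into an emitter surrounded by grounded conductors. The conductors are then moved toward the emitter through a family of free boundary problems, along which the positive mass theorem yields a monotone quantity.
\end{abstract}

\section{Introduction and statements of results}

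In this paper we estimate the mass of an asymptotically flat manifold whose metric collapses along the boundary. The model is the Schwarzschild metric of negative mass $-2r_0^{n-2}$,
\beq\label{schw}
\Big(1-\frac{r_0^{n-2}}{|z|^{n-2}}\Big)^{\frac4{n-2}}|dz|^2, \qquad |z|>r_0 .
\eeq
It is scalar-flat but incomplete, so the positive mass theorem does not apply to it. Bray's proposal, developed with Jauregui in \cite{BJ}, is that such singularities have a mass of their own, and that the total mass is never smaller. The physical background and many examples can be found in that paper, and we begin with the definitions.

Let $n\ge3$, let $\omega$ be the area of the unit sphere in $\Rbb^n$, and put
\beq
k=(n-2)\omega, \qquad \gamma=\frac{n-2}{2(n-1)}, \qquad q=\frac{2(n-1)}{n}.
\eeq
Let $M$ be a connected smooth $n$-manifold with compact nonempty boundary $\GS$, and let $g$ be a smooth metric in its interior. We call $(M,g)$ asymptotically flat if the complement of a compact set is diffeomorphic to the exterior of a ball, the scalar curvature $R_g$ is integrable there, and $\p^j(g-\delta)=O(|z|^{-\tau-j})$ for $j\le2$ and some $\tau>(n-2)/2$. The ADM mass is
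$$
m(g)=\frac1{2(n-1)\omega}\lim_{r\to\infty}\int_{|z|=r}(\p_jg_{ij}-\p_ig_{jj})\frac{z_i}{r}\,d\sigma .
$$

The boundary consists of {\it zero area singularities} (ZAS) if the areas of hypersurfaces converging to $\GS$ in $C^1$ always tend to $0$. The singularities are {\it regular} if, near $\GS$,
\beq\label{resol}
g=\phi^{\frac4{n-2}}\bar g, \qquad \phi=0 \ \mbox{ and } \ |\nabla\phi|>0 \ \mbox{ on } \GS,
\eeq
where the metric $\bar g$ and the function $\phi\ge0$ are smooth up to $\GS$. Their mass is then
\beq\label{mreg}
\mreg(\bar g,\phi)=-\frac2{(n-2)^2}\left(\frac1\omega\int_\GS|\nabla\phi|_{\bar g}^{\,q}\,d\sigma_{\bar g}\right)^{\frac n{n-1}} .
\eeq
The exponent $q$ makes this number invariant under $(\bar g,\phi)\mapsto(u^{4/(n-2)}\bar g,\phi/u)$. For \eqref{schw} it equals $-2r_0^{n-2}$. For general singularities, let $\GS_i$ be smooth hypersurfaces in the interior converging to $\GS$ in $C^1$, and let $\varphi_i$ be the harmonic function outside $\GS_i$ which vanishes on $\GS_i$ and tends to $1$ at infinity. One sets
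\beq\label{mzas}
\mzas(\GS)=\sup_{\{\GS_i\}}\ \limsup_{i\to\infty}\ \mreg(g,\varphi_i),
\eeq
where the integral in \eqref{mreg} is taken over $\GS_i$.

The {\it Riemannian ZAS inequality} asserts that $m(g)\ge\mzas(\GS)$ if $R_g\ge0$. For $n=3$, Bray and Jauregui \cite{BJ} deduced it from the Riemannian Penrose inequality and an unproved statement called the conformal conjecture. Robbins \cite{Ro} proved it for $n=3$ and connected $\GS$ by inverse mean curvature flow. That method depends on the Gauss--Bonnet formula for connected surfaces, and so it is limited both in the dimension and in the number of singularities. For conformally flat manifolds, non-sharp bounds in all dimensions were obtained in \cite{Ja}. We know of no earlier unconditional proof for several singularities, or for $n\ge4$. Our main result is the following.

\begin{thm}\label{thm:zas}
Let $(M,g)$ be asymptotically flat, of dimension $n\ge3$, with $R_g\ge0$. Suppose that $\GS$ consists of zero area singularities.
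\begin{itemize}
\item[\rm (i)] It holds that $m(g)\ge\mzas(\GS)$.
\item[\rm (ii)] If the singularities are regular as in \eqref{resol}, then $m(g)\ge\mreg(\bar g,\phi)$.
\end{itemize}
\end{thm}

There is no assumption on the topology of $M$ or $\GS$. The conformal conjecture is not used, and we do not prove it.

The theorem has a counterpart without singularities, in which $\GS$ is regarded as a conductor. Suppose that $g$ is smooth up to $\GS$. Let $\varphi$ be harmonic with $\varphi=0$ on $\GS$ and $\varphi\to1$ at infinity, and let $c_\GS=k^{-1}\int_\GS|\nabla\varphi|\,d\sigma$ be the capacity.

\begin{thm}\label{thm:cap}
Let $(M,g)$ be asymptotically flat, of dimension $n\ge3$, smooth up to $\GS$, and with $R_g\ge0$. Then
\beq\label{capineq}
m(g)\ \ge\ 2c_\GS-\frac2{(n-2)^2}\left(\frac1\omega\int_\GS|\nabla\varphi|^{q}\,d\sigma\right)^{\frac n{n-1}} .
\eeq
\end{thm}

No condition on the mean curvature of $\GS$ is needed here. By H\"older's inequality, \eqref{capineq} implies
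$$
\frac{m(g)}{2c_\GS}\ \ge\ 1-\frac1{n-2}\left(\frac1\omega\int_\GS|\nabla\varphi|^{n-1}d\sigma\right)^{\frac1{n-1}} .
$$
Miao \cite{Mi} proved this for $n=3$ when $\GS$ is connected and $H_2(M,\GS)=0$. In that case \eqref{capineq} can also be recovered from his result by a conformal change. For conductors in $\Rbb^n$, \eqref{capineq} becomes
$$
\int_\GS|\nabla\varphi|^q\,d\sigma\ \ge\ (n-2)^q\,\omega\,c_\GS^{(n-1)/n},
$$
with equality for a ball. The monotonicity formulas of Agostiniani and Mazzieri \cite{AM} give the sharp inequalities of this type for exponents at least $2-\frac1{n-1}$. The exponent $q=2-\frac2n$ lies below that range.

\begin{thm}\label{thm:rigid}
Equality holds in Theorem \ref{thm:zas} {\rm (ii)} if and only if $g$ is isometric to \eqref{schw} for some $r_0>0$. Equality holds in \eqref{capineq} if and only if $(M,g)$ is isometric to the exterior of a ball with a metric $u^{4/(n-2)}|dz|^2$, where $u$ is a positive harmonic function tending to $1$ at infinity.
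\end{thm}

We do not treat the case of equality for singularities which are not regular.

The starting point of the proof is a classical device, also used in the work of Kang and Yun \cite{KY} on the field of an emitter near two spherical conductors. They separate off the solution for grounded conductors and apply a Kelvin transform centered at the emitter. The conductors remain grounded, while the source is exchanged for a condition at infinity. We use this exchange in both directions. A regular ZAS is a grounded conductor for $\phi$. Inverting the end of $M$ makes infinity an emitter in a compact scalar-flat manifold, and the conformal factor can be chosen so that the field has constant strength on the conductors. We then move the conductors toward the emitter by solving a one-phase free boundary problem with increasing field strength. At each stage we send the emitter back to infinity and apply the positive mass theorem. This bounds the second variation of the free boundary problem and gives a sharp differential inequality.

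Several other ingredients have known origins. Differentiating a family of minimization problems twice is the method of Bray's thesis \cite{Br97}, where it is applied to the isoperimetric profile. The doubling in section \ref{sec:decom} is that of \cite{BM, Br01}. Free boundaries may be singular when $n\ge5$. We remove their singularities by a weighted conformal blow-up in the manner of \cite{BHHSZ, BW}, and we use the positive mass theorem of Brendle and Wang \cite{BW}. For $n=3,4$ the classical positive mass theorem suffices.

\section{A free boundary approach}\label{sec:free}

In sections \ref{sec:free}--\ref{sec:decom}, $(X,h)$ is a compact connected manifold with nonempty boundary and $R_h=0$. We fix an interior point $p$, the location of the emitter, and assume that near $p$ there are coordinates with
\beq\label{flatp}
h=\beta^{\frac4{n-2}}|dx|^2, \qquad x(p)=0, \qquad \beta(0)=1 .
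\eeq
A function $f$ is $h$-harmonic there exactly when $\beta f$ is harmonic in the Euclidean sense. So the solution of $-\Delta G=k\delta_p$ with $G=0$ on $\p X$ satisfies
\beq\label{robin}
\beta G=|x|^{2-n}-a_X+O(|x|)
\eeq
for a constant $a_X$, with a harmonic remainder. Theorems \ref{thm:zas} and \ref{thm:cap} will be derived from the following estimate, whose proof is completed in section \ref{sec:proofs}.

\begin{prop}\label{prop:emitter}
If $|\nabla G|\le\kappa_0$ on $\p X$, then $a_X\le\big(\kappa_0/(n-2)\big)^{2\gamma}$.
\end{prop}

For $\kappa>\kappa_0$ and $s=\kappa^2$, consider
\beq
J_s(v)=\int_X|\nabla v|^2+s\,|\{v<G\}|, \qquad v\in H^1_0(X).
\eeq

\begin{lem}\label{lem:min}
$J_s$ has a minimizer. Every minimizer $v$ is bounded, satisfies $0\le v\le G$, is harmonic near $p$, and equals $G$ near $\p X$.
\end{lem}

\pf
Existence follows by the direct method. Comparison with $v_+$ gives $v\ge0$. Comparison with $\min(v,t)$ gives
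$$
\int_X|\nabla(v-t)_+|^2\le s\,|\{v>t\}| \qquad\mbox{for all } t>0,
$$
so $v$ is bounded by the Sobolev inequality and Stampacchia's lemma. Small variations near $p$ therefore do not change $\{v<G\}$, and $v$ is harmonic near $p$. The function $\zeta=(v-G)_+$ vanishes near $p$, so $\int\nabla G\cdot\nabla\zeta=0$. Hence $J_s(v-\zeta)=J_s(v)-\int|\nabla\zeta|^2$, and $\zeta=0$.

Choose $t>0$ such that $|\nabla G|<\kappa$ on $\{G\le t\}$. Let $G_t=\min(G,t)$, $\zeta=(G_t-v)_+$ and $A=\{v<G<t\}$. Then
$$
0\le J_s(v+\zeta)-J_s(v)\le\int_X\big(2\nabla G_t\cdot\nabla\zeta-|\nabla\zeta|^2\big)-s|A|\le\int_A\big(|\nabla G|^2-s\big).
$$
Thus $|A|=0$, which is the last assertion. \qed

\medskip
Put $U=G-v$ and $\GO=\{U>0\}$, with $p\in\GO$. Since $G$ is harmonic away from $p$, the function $U$ is a local minimizer of the Alt--Caffarelli functional $\int|\nabla U|^2+\kappa^2|\{U>0\}|$ in the interior of $X\setminus\{p\}$. We use the following standard facts about such minimizers.
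\begin{itemize}
\item[(F1)] $U$ is locally Lipschitz in $X\setminus\{p\}$ and harmonic in $\GO\setminus\{p\}$.
\item[(F2)] $\p\GO$ is the disjoint union of a smooth hypersurface $\GG$ and a compact set $S$. Locally $\GO$ lies on one side of $\GG$, the function $U$ is smooth up to $\GG$, and $|\nabla U|=\kappa$ on $\GG$. The set $S$ is empty if $n\le4$, and has Hausdorff dimension at most $n-5$ otherwise.
\end{itemize}
These are due to \cite{AC, KN, We, CJK, JS}. For variable coefficients see \cite{DS}, and see \cite{LS}, where the theory is carried out on Riemannian manifolds for the same free boundary condition.

By the maximum principle $\GO$ is connected, and $U$ is its Green function. The expansion \eqref{robin} holds for $U$ with the constant $a_\GO=a_X+v(p)\ge a_X$. Since $v$ is harmonic in $\GO$, testing with $(U-t)_+$ and letting $t\to0$ gives $\int\nabla v\cdot\nabla U=0$. Hence $\int|\nabla v|^2=\int\nabla v\cdot\nabla G=kv(p)$, and
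\beq\label{Jdef}
\Jcal(s):=ka_X+\min J_s=ka_\GO+s|\GO| .
\eeq
The function $\Jcal$ is concave, being a minimum of affine functions. Where it is differentiable, $\Jcal'(s)=|\GO|$.

Let $\GO^*=\GO\cup\GG$. This is a manifold with boundary, and $\GG\ne\emptyset$ because $S$ is too small to separate $X$. Let $\nu$ be the outward normal on $\GG$, and $H$ the mean curvature, positive for a ball. Let $\Dcal$ be the space of Lipschitz functions with compact support in $\GO^*$. For $F\in\Dcal$ define
\beq
Q(F)=\int_\GO|\nabla F|^2+\int_\GG HF^2, \qquad \av F=\frac\kappa k\int_\GG F .
\eeq

\begin{lem}\label{lem:second}
Suppose that $\Jcal$ has a second order Taylor expansion at $s$, and let $\lambda=-2s^2\Jcal''(s)/k$. Then
\beq\label{stable}
Q(F)\ge0 \quad\mbox{and}\quad k\av F^2\le\lambda\,Q(F) \qquad\mbox{for all } F\in\Dcal .
\eeq
\end{lem}

\pf
By density we may take $F$ smooth. Let $y$ be the signed distance to $\GG$, positive in $\GO$. Near $\GG\cap{\rm supp}\,F$, extend $U$ and $F$ smoothly across $\GG$. The volume element is $(1-Hy+O(y^2))\,dy\,d\sigma$. Since $U$ is harmonic in $\GO$ near $\GG$, the extensions satisfy
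\beq\label{Uexp}
U=\kappa\big(y+\tfrac12Hy^2\big)+O(y^3), \qquad F=F_0+F_1y+O(y^2).
\eeq
For small $|t|$ let $U_t=(U-tF)_+$, formed with these extensions, and let $v_t=G-U_t$. With $e=t/\kappa$, the boundary of $\{U_t>0\}$ is the graph $y=d$, where
$$
d=eF_0+e^2\big(F_0F_1-\tfrac12HF_0^2\big)+O(t^3).
$$
Therefore
\beq\label{volvar}
|\{U_t>0\}|=|\GO|-\int_\GG\big(eF_0+e^2F_0F_1-e^2HF_0^2\big)+O(t^3).
\eeq
In the layer between $y=0$ and $y=d$ we have $|\nabla(U-tF)|^2=\kappa^2(1+2Hy-2eF_1)+O(t^2)$. The signed integral of this function over the layer is thus $\kappa^2\int_\GG(eF_0-e^2F_0F_1)+O(t^3)$. We also have
$$
\int_X\nabla G\cdot\nabla(U-U_t)=ktF(p), \qquad \int_\GO\nabla U\cdot\nabla F=kF(p)-\kappa\int_\GG F .
$$
It follows that
$$
\int_X\big(|\nabla v_t|^2-|\nabla v|^2\big)=2t\kappa\int_\GG F+t^2\int_\GO|\nabla F|^2-\kappa^2\int_\GG\big(eF_0-e^2F_0F_1\big)+O(t^3).
$$
Adding $\kappa^2$ times the change of volume in \eqref{volvar}, we obtain $J_s(v_t)=J_s(v)+t^2Q(F)+O(t^3)$. Now use $v_t$ as a competitor for $J_{s+\delta}$:
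$$
\Jcal(s+\delta)\le\Jcal(s)+\delta|\GO|+t^2Q(F)-\frac{\delta t}\kappa\int_\GG F+O\big(|t|^3+|\delta|t^2\big).
$$
So the quadratic form $t^2Q(F)-\delta t\kappa^{-1}\int_\GG F-\frac12\Jcal''(s)\delta^2$ in $(t,\delta)$ is nonnegative. Its leading coefficient and its discriminant give \eqref{stable}. \qed

\section{Construction of auxiliary functions near the singular set}\label{sec:aux}

In this section and the next we fix a minimizer for which \eqref{stable} holds, and put
\beq
\|F\|^2=\gamma\,Q(F)+\frac1{50}\int_\GO|\nabla F|^2 .
\eeq
We also fix a smooth nondecreasing concave function $\Theta$ with $\Theta(t)=t$ for $t\le1/4$ and $\Theta(t)=1/2$ for $t\ge3/4$. The function $\mu=-\Delta\Theta(U)$ is smooth, nonnegative, not identically zero, and compactly supported in $\GO$. Green's formula gives
\beq\label{trace}
k\av F=\int_\GO\mu F-\int_\GO\nabla\Theta(U)\cdot\nabla F, \qquad F\in\Dcal .
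\eeq
By (F1) and \eqref{stable}, $|\int\mu F|\le C\|F\|$. Since $\GO^*$ is connected, local Poincar\'e inequalities then yield
\beq\label{local}
\|F\|_{H^1(K)}\le C_K\|F\| \qquad\mbox{for every compact } K\subset\GO^* .
\eeq

The two lemmas below are trivial if $S=\emptyset$, with $W=0$ in the first one. If $S\ne\emptyset$, then $n\ge5$. By (F2), for each $j\ge1$ we can cover $S$ by finitely many geodesic balls $B_i$ of $X$, centered on $S$, whose radii $r_i$ satisfy
\beq\label{cover}
\sum r_i^{\,n-9/2}\le2^{-j}.
\eeq
We take all radii small and, using Sard's theorem, such that the spheres $\p(2B_i)$ are transversal to $\GG$. From now on $i$ runs over the balls of all these covers. Every compact subset of $\GO^*$ meets only finitely many of the balls $2B_i$.

\begin{lem}\label{lem:W}
There is a smooth function $W\ge0$ on $\GO^*$ with the following properties.
\begin{itemize}
\item[\rm (i)] $W=0$ near $p$, $\p_\nu W=0$ on $\GG$, and $\Delta W\le0$ outside a compact set $K_0\subset\GO$.
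\item[\rm (ii)] For every $\Ge>0$, the metric $(1+\Ge W)^{4/5}h$ is complete on $\GO^*$.
\end{itemize}
\end{lem}

\pf
Let $D\subset2D\subset\GO$ be small closed coordinate balls centered at $p$. Let $v_i$ minimize $\int_\GO|\nabla v|^2$ among the functions in $H^1(\GO)$ which equal $0$ on $D$ and $1$ on $\GO\cap2B_i$. Then $0\le v_i\le1$, and a cut-off function shows that its energy $e_i$ is at most $Cr_i^{n-2}$. Outside $D\cup\overline{2B_i}$ the function $v_i$ is harmonic and satisfies $\p_\nu v_i=0$ on $\GG$. It is continuous on $\GO^*$ by transversality. Thus $\Theta(v_i)$ is smooth and superharmonic on $\GO^*\setminus D$, has zero normal derivative, and equals $1/2$ on $2B_i$.

Test the equation with $1-v_i-\chi$, where $\chi$ is a cut-off function equal to $1$ on $D$ and supported in $2D$. This shows that the flux of $v_i$ through $\p D$ is $e_i$. Comparison on $2D\setminus D$ then gives $\min_{\p(2D)}v_i\le Ce_i$. Let $K\subset\GO^*\setminus D$ be compact. By Harnack's inequality, which holds up to $\GG$, we have $v_i\le C_Kr_i^{n-2}$ on $K$ for all but finitely many $i$. In particular $\Theta(v_i)=v_i$ on $K$ for all but finitely many $i$. By \eqref{cover} and elliptic estimates, the series
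$$
\sum_ir_i^{-5/2}\,\Theta(v_i)
$$
converges in $C^\infty$ on compact subsets of $\GO^*\setminus D$. Let $W$ be its product with a smooth function, with values in $[0,1]$, which vanishes near $D$ and equals $1$ outside $2D$. Then (i) holds.

To prove (ii), consider a path which leaves every compact subset of $\GO^*$. We may assume that its $h$-length is finite, so that it converges to a point of $S$. This point lies in balls $B_i$ of arbitrarily small radius, so every tail of the path crosses some annulus $2B_i\setminus B_i$. There $(1+\Ge W)^{2/5}\ge(\Ge/2)^{2/5}r_i^{-1}$. Every tail thus has length at least $(\Ge/2)^{2/5}$ in the new metric, and the total length is infinite. \qed

\begin{lem}\label{lem:lower}
Let $\xi$ be smooth and positive on $\GO^*$, with $\Delta\xi\le0$ in $\GO$ and $\p_\nu\xi+\gamma H\xi\ge0$ on $\GG$. Then $\inf\xi>0$.
\end{lem}

\pf
Consider the barrier
$$
Z=|\nabla U|^2+\Big(\frac2\gamma-1\Big)\kappa^2+BU^2, \qquad B=\max_X|{\rm Ric}_h| .
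$$
By Bochner's formula $\Delta Z\ge0$ in $\GO\setminus\{p\}$. On $\GG$ we have $Z=2\kappa^2/\gamma$ and, by \eqref{Uexp}, $\p_\nu Z=-2H\kappa^2$. Hence $\p_\nu Z+\gamma HZ=0$. The quotient $\zeta=\xi/Z$ therefore satisfies
$$
{\rm div}(Z^2\nabla\zeta)\le0 \ \mbox{ in } \GO\setminus\{p\}, \qquad \p_\nu\zeta\ge0 \ \mbox{ on } \GG .
$$
On $\{U<1\}$ the function $Z$ lies between two positive constants, by (F1).

Let $\zeta_0>0$ be the minimum of $\zeta$ on the compact set $\{U=1\}$. Let $f=(\zeta_0-\zeta)_+$ on $\{U<1\}$ and $f=0$ elsewhere. The covers \eqref{cover} provide functions $\eta_j\in\Dcal$ with $\eta_j\to1$ pointwise and $\int|\nabla\eta_j|^2\to0$. Testing with $\eta_j^2f$ gives
$$
\int_\GO Z^2\eta_j^2|\nabla f|^2\le4\int_\GO Z^2f^2|\nabla\eta_j|^2\to0 .
$$
So $f$ is constant, and hence zero. Thus $\xi\ge\zeta_0Z$ on $\{U<1\}$. The rest of $\GO^*$ is compact, and the lemma follows. \qed

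\section{Decomposition of the conformal factor}\label{sec:decom}

In this section we send the emitter to infinity and prove the following proposition.

\begin{prop}\label{prop:key}
If \eqref{stable} holds, then $\lambda\ge2\gamma\,a_\GO$.
\end{prop}

For a metric $\tilde g$ and a positive function $\rho$, write
$$
\Scal=R_{\tilde g}-2\Delta\log\rho-\frac{n+1}{n+2}|d\log\rho|^2, \qquad \Bcal(f)=\int\rho\Big(|df|^2+\frac12\Scal f^2\Big)dv_{\tilde g} .
$$
We use the following case of \cite[Theorem 1.5]{BW}. The $O$-terms in it may be differentiated any number of times.

\begin{thm}[Brendle--Wang]\label{thm:BW}
Let $(N,\tilde g)$ be a complete $n$-manifold with an end on which $\tilde g=(1+\alpha|z|^{2-n})|dz|^2+O(|z|^{1-n})$. If $n=3$, assume that there is no other end. Let $\rho$ and $P$ be smooth positive functions, with $\rho=1$ and $P=O(|z|^{-n-1})$ on this end. Suppose that $\Bcal(f)\ge\int\rho Pf^2dv_{\tilde g}$ for every smooth $f$ which is constant far out in this end and has bounded support outside it. Then $\alpha>0$.
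\end{thm}

The conformal factor will be the sum of the grounded solution $U$ and a function $\xi$ which carries the boundary values. Let $\Ge>0$ be small. Below, $o(1)$ refers to the limit $\Ge\to0$. Put
$$
w=1+\Ge W, \qquad V=\frac3{25}\,|\nabla\log w|^2 .
$$
By \eqref{local} and a partition of unity, there is a bounded smooth function $\psi>0$ on $\GO^*$ such that $|\int\psi F|\le\|F\|$ for all $F\in\Dcal$.

\begin{lem}\label{lem:xi}
For small $\Ge$ there is a smooth function $\xi$ on $\GO^*$, with $\inf\xi>0$, such that
\beq\label{xieq}
\begin{cases}
-\Delta\xi=V(\xi+U)+\Ge\psi &\mbox{in } \GO,\\
\p_\nu\xi+\gamma H\xi=\kappa/2 &\mbox{on } \GG,
\end{cases}
\eeq
and $\xi(p)\le\lambda/(2\gamma)+o(1)$.
\end{lem}

\pf
Expand $\int|\nabla F-\frac12F\nabla\log w|^2\ge0$, integrate by parts, and use Lemma \ref{lem:W} (i). For $F\in\Dcal$ and $\Ge\le1$ this gives the Hardy inequality
\beq\label{hardy}
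\int_\GO VF^2\le\frac{12}{25}\int_\GO|\nabla F|^2+C\Ge\int_{K_0}F^2 .
\eeq
Define
$$
E(F)=\int_\GO\big(|\nabla F|^2-VF^2\big)+\gamma\int_\GG HF^2=\gamma Q(F)+\int_\GO\big((1-\gamma)|\nabla F|^2-VF^2\big).
$$
Since $1-\gamma>1/2$, it follows from \eqref{hardy} and \eqref{local} that
\beq\label{coercive}
(1-C\Ge)\|F\|^2\le E(F)\le C\|F\|^2 .
\eeq

Apply \eqref{hardy} with $\Ge=1$ to $(U-t)_+$, cut off near $p$, and let $t\to0$. We see that $\int VU^2<\infty$ for $\Ge=1$. As $\Ge\to0$ the function $V$ decreases pointwise to $0$, so $\int VU^2=o(1)$. Consequently the functional $\ell(F)=\int_\GO(VU+\Ge\psi)F$ satisfies $|\ell(F)|\le o(1)\|F\|$.

Let $F_j\in\Dcal$ be a minimizing sequence for $E(F)-k\av F-2\ell(F)$. Replacing $F_j$ by $|F_j|$, we may assume $F_j\ge0$. By \eqref{coercive} the sequence is Cauchy for $\|\cdot\|$. It therefore converges in $H^1_{\rm loc}(\GO^*)$ to a function $\xi\ge0$, and $\nabla F_j\to\nabla\xi$ in $L^2(\GO)$. The limit is a weak solution of \eqref{xieq}, and it is smooth on $\GO^*$ (recall that $V=0$ near $p$). It is positive in $\GO$ by the strong maximum principle. It is positive on $\GG$ as well, since at a zero on $\GG$ we would have $\p_\nu\xi\le0$. Lemma \ref{lem:lower} now gives $\inf\xi>0$.

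By \eqref{stable}, $|\av F|\le(\lambda/(k\gamma))^{1/2}\|F\|$. Since the sequence is minimizing, $E(F_j)-\frac k2\av{F_j}-\ell(F_j)\to0$. Together with \eqref{coercive}, these facts give
\beq\label{avbound}
\lim_j\|F_j\|\le\frac12\Big(\frac{k\lambda}\gamma\Big)^{1/2}+o(1), \qquad \lim_j\av{F_j}\le\frac\lambda{2\gamma}+o(1).
\eeq
We pass to the limit in \eqref{trace}. The function $U-\Theta(U)$ has compact support in $\GO$ and satisfies $-\Delta(U-\Theta(U))=k\delta_p-\mu$. Thus
$$
k\lim_j\av{F_j}=k\xi(p)-\int_\GO\nabla U\cdot\nabla\xi .
$$
Finally, testing \eqref{xieq} with $(U-t)_+$ and letting $t\to0$, we obtain
$$
\int_\GO\nabla U\cdot\nabla\xi=\int_\GO U\big(V\xi+VU+\Ge\psi\big)=o(1),
$$
because $\int V\xi^2$ is bounded by \eqref{hardy} and \eqref{avbound}. The estimate of $\xi(p)$ follows. \qed

\medskip
\noindent{\sl Proof of Proposition \ref{prop:key}}.
Glue two copies $\GO^*_\pm$ of $\GO^*$ along $\GG$, using the normal geodesic collar to define the smooth structure. Remove the point $p$ from $\GO^*_+$, and call the resulting manifold $N$. Extend $h$ and $w$ evenly, and set
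\beq\label{decom}
u=\begin{cases} U+\xi &\mbox{on } \GO^*_+,\\ \xi &\mbox{on } \GO^*_-,\end{cases}
\qquad \tilde g=u^{\frac4{n-2}}\,w^{\frac45}\,h, \qquad \rho=w^{-\frac{2(n-1)}5}.
\eeq
The pair $(\tilde g,\rho)$ is locally Lipschitz on $N$, and smooth up to $\GG$ from each side. Near the deleted point we have $\rho=1$ and, in the inverted coordinates $z=x/|x|^2$,
\beq\label{end}
\tilde g=\Big(1+(\xi(p)-a_\GO)|z|^{2-n}+O(|z|^{1-n})\Big)^{\frac4{n-2}}|dz|^2 .
\eeq
The metric $\tilde g$ is complete, by Lemma \ref{lem:W} (ii) and $\inf\xi>0$. If $n\le4$, then \eqref{end} is the only end.

Suppose that $\tilde g=e^{2b}g_1$ and $\rho=e^{-(n-1)b}$ for some metric $g_1$ and function $b$. The conformal transformation laws give
$$
e^{2b}\Scal=R_{g_1}-\frac{3(n-1)}{n+2}|db|_{g_1}^2 .
$$
Take $g_1=u^{4/(n-2)}h$ and $b=\frac25\log w$. By \eqref{xieq}, $-\Delta u\ge Vu+\Ge\psi$ on both sides of $\GG$. Since $2/\gamma=4(n-1)/(n-2)$ and $R_h=0$, we obtain
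\beq\label{Spos}
u^{\frac4{n-2}}w^{\frac45}\Scal=-\frac2\gamma\frac{\Delta u}u-\frac{12(n-1)}{25(n+2)}|\nabla\log w|^2\ \ge\ \frac2\gamma\,\frac{\Ge\psi}u>0 .
\eeq
On the end \eqref{end} equality holds here, so $\Scal=O(|z|^{-n-2})$.

On $\GG$ we have $\p_\nu w=0$. The sum of the outward $\tilde g$-mean curvatures of the two sides is therefore a positive multiple of
\beq\label{jump}
\p_\nu(U+\xi)+\p_\nu\xi+2\gamma H\xi=-\kappa+2(\p_\nu\xi+\gamma H\xi)=0 .
\eeq

It remains to smooth the pair $T=(\tilde g,\log\rho)$ along $\GG$. In local coordinates,
\beq\label{divform}
\rho\,\Scal\sqrt{\det\tilde g}=\p_i\mathcal{X}^i(T,\p T)+\mathcal{Y}(T,\p T),
\eeq
where $\mathcal X$ is linear and $\mathcal Y$ is quadratic in $\p T$, with coefficients smooth in $T$. The jump of the normal component of $\mathcal X$ across $\GG$ is a multiple of the sum, over the two sides, of the mean curvature plus the outward derivative of $\log\rho$. This sum is zero by \eqref{jump}. So \eqref{divform} holds across $\GG$ in the sense of distributions.

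Take a locally finite cover of $N$ by compact coordinate balls $K_l$ and a subordinate partition of unity. Mollify those pieces of $T$ whose supports meet $\GG$. We obtain a smooth pair $T'$, equal to $T$ far out in the end \eqref{end}, such that $T'-T$ is as small as we wish in $C^0\cap W^{1,n}(K_l)$ for each $l$. Let $\Bcal'$ be the form associated with $T'$. Integrate \eqref{divform} by parts against $f^2$, using the partition of unity, and apply the H\"older and Sobolev inequalities. For any prescribed numbers $\delta_l>0$ we can then arrange that
$$
|\Bcal'(f)-\Bcal(f)|\le\sum_l\delta_l\|f\|^2_{H^1(K_l)} .
$$
By \eqref{Spos}, $\|f\|^2_{H^1(K_l)}\le C_l\Bcal(f)$. We may thus assume that $\Bcal'\ge\frac12\Bcal$, and that the new metric is at least $\frac12\tilde g$ and hence complete. The hypotheses of Theorem \ref{thm:BW} now hold for $T'$, with a sufficiently small smooth function $P>0$ which equals $\Scal/8$ far out in the end.

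We infer from \eqref{end} that $\xi(p)>a_\GO$. By Lemma \ref{lem:xi}, $a_\GO\le\lambda/(2\gamma)+o(1)$. Letting $\Ge\to0$ completes the proof. \qed

\medskip
If $S=\emptyset$, as is the case for $n\le4$, then $w=\rho=1$ and $\GG$ is compact. In that case \eqref{Spos}, \eqref{jump} and Miao's version for corners \cite{Mi02} of the classical positive mass theorem \cite{SY, Sc} give $\xi(p)\ge a_\GO$ directly, in the dimensions which that theorem covers.

\section{Proofs of Theorems \ref{thm:zas} and \ref{thm:cap}}\label{sec:proofs}

\subsection{Estimate for $a_X$}

\noindent{\sl Proof of Proposition \ref{prop:emitter}}.
We may assume that $a_X>0$. Let $s_0=\kappa_0^2$. For $s>s_0$ put $c(s)=\Jcal(s)-s\Jcal'(s)$, using the right derivative. Since $\Jcal$ is concave, $c$ is nondecreasing. Moreover, at almost every $s$ the function $\Jcal$ has a second order expansion and $c'=-s\Jcal''$. At such a point \eqref{Jdef} gives $c(s)=ka_\GO\ge ka_X$. Lemma \ref{lem:second} and Proposition \ref{prop:key} give
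$$
s\,c'(s)=\frac{k\lambda}2\ge\gamma\,c(s).
$$
The singular part of the derivative of $c$ is nonnegative. So $s^{-\gamma}c(s)$ is nondecreasing, and $c(s)\ge ka_X(s/s_0)^\gamma$. Since $(\Jcal/s)'=-c/s^2$ and $\Jcal>0$, we obtain
\beq\label{Jlower}
\Jcal(s)\ge s\int_s^\infty\frac{c(t)}{t^2}\,dt\ge\frac{ka_X}{1-\gamma}\Big(\frac s{s_0}\Big)^\gamma .
\eeq

For large $s$, define $r$ by $s=(n-2)^2r^{2-2n}$. Use the competitor
$$
v=G-\beta^{-1}\big(|x|^{2-n}-r^{2-n}\big)_+,
$$
whose Dirichlet energy is $kv(p)=k(r^{2-n}-a_X)$. As $s\to\infty$, it gives
\beq\label{Jupper}
\Jcal(s)\le kr^{2-n}+(1+o(1))\frac{s\,\omega r^n}n=(1+o(1))\frac k{1-\gamma}\Big(\frac s{(n-2)^2}\Big)^\gamma .
\eeq
Comparing \eqref{Jlower} and \eqref{Jupper}, we conclude that $a_X\le\big(s_0/(n-2)^2\big)^\gamma$. \qed

\subsection{The Kelvin transform}

Let $\bar g$ be an asymptotically flat metric which is smooth up to $\GS$. Let $\dot H$ be the completion, in the norm $\|\nabla F\|_{L^2}$, of the smooth functions with compact support in the interior of $M$. It embeds in $L^{2n/(n-2)}$. Put
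$$
L_{\bar g}=-\frac2\gamma\Delta+R_{\bar g}, \qquad E_{\bar g}(F)=\int_M\Big(\frac2\gamma|\nabla F|^2+R_{\bar g}F^2\Big)dv_{\bar g} .
$$
If $E_{\bar g}$ is coercive on $\dot H$, then the Dirichlet problem for $L_{\bar g}$ is uniquely solvable and the maximum principle holds.

\begin{lem}\label{lem:kelvin}
Suppose that $\bar g=|dz|^2$ near infinity and that $E_{\bar g}$ is coercive on $\dot H$. Let $\phi$ solve $L_{\bar g}\phi=0$, with $\phi=0$ on $\GS$ and $\phi=1-c|z|^{2-n}+O(|z|^{1-n})$ at infinity. Then $-2c\ge\mreg(\bar g,\phi)$.
\end{lem}

\pf
By Hopf's lemma $|\nabla\phi|>0$ on $\GS$. Let $u$ be the solution of
\beq\label{gauge}
L_{\bar g}u=0 \ \mbox{ in } M, \qquad u=|\nabla\phi|^{\frac{n-2}n} \ \mbox{ on } \GS, \qquad u\to0 \ \mbox{ at infinity}.
\eeq
Then $u>0$, and $u=b|z|^{2-n}+O(|z|^{1-n})$ with $b>0$. The metric $h=u^{4/(n-2)}\bar g$ is scalar-flat. In the coordinates $x=b^{2/(n-2)}z/|z|^2$ it has the form \eqref{flatp}, where $\beta=b^{-1}|z|^{n-2}u$ is the Kelvin transform of $u$. The function $\beta$ is harmonic across $x=0$, so $h$ is a smooth metric on the one-point compactification $X=M\cup\{p\}$.

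The function $G=\phi/(bu)$ is $h$-harmonic in $M$, vanishes on $\GS$, and satisfies
$$
\beta G=b^{-2}|z|^{n-2}\phi=|x|^{2-n}-b^{-2}c+O(|x|).
$$
Thus $G$ is the Green function of section \ref{sec:free}, and $a_X=c/b^2$. By the boundary condition in \eqref{gauge}, $|\nabla G|_h=1/b$ on $\GS$, and the $h$-area of $\GS$ is $I=\int_\GS|\nabla\phi|^q\,d\sigma_{\bar g}$. The total flux of $G$ is $k$, so $(n-2)b=I/\omega$. Proposition \ref{prop:emitter} with $\kappa_0=1/b$ now yields
$$
c\le b^2\big((n-2)b\big)^{-\frac{n-2}{n-1}}=\frac1{(n-2)^2}\Big(\frac I\omega\Big)^{\frac n{n-1}},
$$
which is the assertion. \qed

\medskip
\noindent{\sl Proof of Theorem \ref{thm:zas} {\rm (ii)}}.
Extend $(\bar g,\phi)$ to all of $M$ so that $g=\phi^{4/(n-2)}\bar g$, with $\phi>0$ in the interior and $\phi=1$ outside a compact set. Then $L_{\bar g}\phi\ge0$. For $F$ in $\dot H$ or in $\phi+\dot H$,
\beq\label{ground}
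E_{\bar g}(F)\ge\int_M\Big(\frac2\gamma\,\big|\nabla(F/\phi)\big|_g^2+R_g\,(F/\phi)^2\Big)dv_g .
\eeq
Indeed, equality holds by conformal covariance when $F$ or $F-\phi$ is smooth and compactly supported in the interior. The general case follows by lower semicontinuity.

It follows that $E_{\bar g}$ is coercive on $\dot H$. Otherwise there are $F_j$ with $\|\nabla F_j\|_{L^2}=1$ and $E_{\bar g}(F_j)\to0$. Since $R_{\bar g}\in L^{n/2}$, a weak limit $F$ is nonzero and has $E_{\bar g}(F)\le0$. By \eqref{ground} it is a multiple of $\phi$, which is impossible for a function in $L^{2n/(n-2)}$.

Let $\phi_\infty$ minimize $E_{\bar g}$ on $\phi+\dot H$, and let $\Ecal$ be the minimum. By \eqref{ground}, $\Ecal\ge0$, and $\Ecal=0$ only if $R_g\equiv0$. By the maximum principle $0\le\phi_\infty\le\phi$. Hence
\beq\label{mregmono}
\mreg(\bar g,\phi_\infty)\ge\mreg(\bar g,\phi).
\eeq

We now cut off the metric in the usual way. Let $\bar g_j=\delta+\chi(z/j)(\bar g-\delta)$ on the end, where $\chi$ is a compactly supported cut-off function equal to $1$ on the unit ball. Let $\bar g_j=\bar g$ elsewhere. Then $\bar g_j\to\bar g$ uniformly and, since $\tau>(n-2)/2$, we have $R_{\bar g_j}\to R_{\bar g}$ in $L^{n/2}\cap L^{2n/(n+2)}$. Also $R=\p_i(\p_lg_{il}-\p_ig_{ll})+O(|z|^{-2\tau-2})$ for all these metrics, so the divergence theorem gives
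$$
E_{\bar g_j}(\phi)\to E_{\bar g}(\phi)-2(n-1)\omega\,m(g).
$$
For $\eta\in\dot H$, write
$$
E_{\bar g_j}(\phi+\eta)=E_{\bar g_j}(\phi)+2\int_M\eta\,L_{\bar g_j}\phi\,dv_{\bar g_j}+E_{\bar g_j}(\eta).
$$
The linear and the quadratic parts converge in norm on $\dot H$. Thus $E_{\bar g_j}$ is coercive for large $j$, and its minimizers $\phi_j$ on $\phi+\dot H$ satisfy $\phi_j-\phi_\infty\to0$ in $\dot H$. By elliptic estimates the convergence is $C^1$ near $\GS$. Furthermore,
$$
E_{\bar g_j}(\phi_j)\to\Ecal-2(n-1)\omega\,m(g).
$$
If $\phi_j=1-c_j|z|^{2-n}+O(|z|^{1-n})$, then $E_{\bar g_j}(\phi_j)=4(n-1)\omega c_j$ by Green's formula. We apply Lemma \ref{lem:kelvin}, let $j\to\infty$, and use \eqref{mregmono} to obtain
\beq\label{final}
m(g)\ge\mreg(\bar g,\phi)+\frac{\Ecal}{2(n-1)\omega}.
\eeq
Since $\Ecal\ge0$, this proves (ii). \qed

\medskip
\noindent{\sl Proofs of Theorem \ref{thm:cap} and Theorem \ref{thm:zas} {\rm (i)}}.
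In the setting of Theorem \ref{thm:cap}, the metric $g'=\varphi^{4/(n-2)}g$ is asymptotically flat, with scalar curvature $\varphi^{-4/(n-2)}R_g\ge0$ and mass $m(g)-2c_\GS$. It has regular singularities on $\GS$, with \eqref{resol} given by the pair $(g,\varphi)$. Theorem \ref{thm:zas} (ii) for $g'$ is exactly \eqref{capineq}.

In the setting of Theorem \ref{thm:zas} (i), apply \eqref{capineq} to the region outside $\GS_i$. This gives $m(g)\ge\mreg(g,\varphi_i)$ for every $i$. By \eqref{mzas}, $m(g)\ge\mzas(\GS)$. \qed

\section{Proof of Theorem \ref{thm:rigid}}

We use the mass-capacity inequality of Bray \cite{Br01}, in the form given for all dimensions by Hirsch and Miao \cite[Theorem 1.5]{HM}. It concerns a metric $\hat g$ as in Theorem \ref{thm:cap} for which the mean curvature of $\GS$, with respect to the normal pointing into $M$, is nonpositive. It states that $m(\hat g)\ge c_\GS$, and that equality holds only for the exterior of a rotationally symmetric sphere in a Schwarzschild manifold.

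Suppose that $m(g)=\mreg(\bar g,\phi)$. By \eqref{final}, $\Ecal=0$. Thus $R_g\equiv0$, that is, $L_{\bar g}\phi=0$. Let $u$ be the solution of \eqref{gauge}, and for $\theta>0$ put
$$
\hat g=(\phi+\theta u)^{\frac4{n-2}}\bar g, \qquad \varphi=\frac\phi{\phi+\theta u}.
$$
The metric $\hat g$ is scalar-flat, asymptotically flat and smooth up to $\GS$. The function $\varphi$ is its capacity potential, and $g=\varphi^{4/(n-2)}\hat g$. On $\GS$ the field strength $|\nabla\varphi|_{\hat g}$ is the constant $\kappa=\theta^{-n/(n-2)}$. Write the $\hat g$-area of $\GS$ as $|\GS|=\omega r^{n-1}$. Then $\kappa r$ is a positive multiple of $1/\theta$, and we choose $\theta$ so that $\kappa r=(n-2)/2$. With this choice,
$$
c_\GS=\frac{r^{n-2}}2=-\mreg(\hat g,\varphi).
$$
Since $m(g)=m(\hat g)-2c_\GS$ and $\mreg(\hat g,\varphi)=\mreg(\bar g,\phi)$, our assumption means that
\beq\label{meqc}
m(\hat g)=c_\GS .
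\eeq

Let $\zeta\ge0$ be smooth on $\GS$. Move $\GS$ into $M$ along the normal by the distance $t\zeta$, where $t>0$ is small. Let $\GS_t$, $\varphi_t$ and $c_t$ be the new boundary, potential and capacity. By Schauder estimates, $|\nabla\varphi_t|=\kappa+O(t)$ on $\GS_t$. Taylor's formula then gives
$$
\int_{\GS_t}|\nabla\varphi_t|^q\,d\sigma=q\kappa^{q-1}kc_t-(q-1)\kappa^q|\GS_t|+O(t^2).
$$
Since $kc_\GS=\kappa|\GS|$ and $qn/(n-1)=2$, it follows that
$$
-\mreg(\hat g,\varphi_t)=c_\GS+2(c_t-c_\GS)-\frac{n-2}{n-1}\,c_\GS\,\frac{|\GS_t|-|\GS|}{|\GS|}+O(t^2).
$$
We insert this and \eqref{meqc} into the inequality \eqref{capineq} for the region outside $\GS_t$, and obtain $|\GS_t|\le|\GS|+O(t^2)$. As $\zeta\ge0$ is arbitrary, the mean curvature of $\GS$ is nonpositive.

By \eqref{meqc} and the theorem quoted above, $(M,\hat g)$ is isometric to a region $\{|z|\ge r_0\}$ with the metric $\hat u^{4/(n-2)}|dz|^2$, where $\hat u=1+\frac12m(\hat g)|z|^{2-n}$. The product $\varphi\hat u$ is harmonic in the Euclidean sense, vanishes for $|z|=r_0$, and tends to $1$. Therefore it equals $1-(r_0/|z|)^{n-2}$, and $g$ is the metric \eqref{schw}. Conversely, for \eqref{schw} both masses are $-2r_0^{n-2}$.

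Finally, equality in \eqref{capineq} for a metric $g$ is the same as equality in Theorem \ref{thm:zas} (ii) for $g'=\varphi^{4/(n-2)}g$. If it holds, the argument above shows that $g$ is scalar-flat and conformal, up to the boundary, to the Euclidean exterior of a ball, with conformal factor tending to $1$. So $g$ has the stated form. If $g$ has that form, then $\varphi=(1-(r_0/|z|)^{n-2})/u$, where $r_0$ is the radius of the ball. Then $g'$ is \eqref{schw}, and equality holds. \qed

\begin{thebibliography}{99}

\bibitem{AM} V. Agostiniani and L. Mazzieri, Monotonicity formulas in potential theory, Calc. Var. Partial Differential Equations 59 (2020), Paper No. 6.

\bibitem{AC} H. W. Alt and L. A. Caffarelli, Existence and regularity for a minimum problem with free boundary, J. Reine Angew. Math. 325 (1981), 105--144.

\bibitem{BHHSZ} Y. Bi, T. Hao, S. He, Y. Shi and J. Zhu, A proof for the Riemannian positive mass theorem up to dimension 19, arXiv:2603.02769.

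\bibitem{Br97} H. L. Bray, The Penrose inequality in general relativity and volume comparison theorems involving scalar curvature, Ph.D. thesis, Stanford University, 1997.

\bibitem{Br01} H. L. Bray, Proof of the Riemannian Penrose inequality using the positive mass theorem, J. Differential Geom. 59 (2001), 177--267.

\bibitem{BJ} H. L. Bray and J. L. Jauregui, A geometric theory of zero area singularities in general relativity, Asian J. Math. 17 (2013), 525--559.

\bibitem{BW} S. Brendle and Y. Wang, A dimension descent scheme for the positive mass theorem in arbitrary dimension, arXiv:2604.08473.

\bibitem{BM} G. L. Bunting and A. K. M. Masood-ul-Alam, Nonexistence of multiple black holes in asymptotically Euclidean static vacuum space-time, Gen. Relativity Gravitation 19 (1987), 147--154.

\bibitem{CJK} L. A. Caffarelli, D. Jerison and C. E. Kenig, Global energy minimizers for free boundary problems and full regularity in three dimensions, Contemp. Math. 350 (2004), 83--97.

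\bibitem{DS} D. De Silva, Free boundary regularity for a problem with right hand side, Interfaces Free Bound. 13 (2011), 223--238.

\bibitem{HM} S. Hirsch and P. Miao, A positive mass theorem for manifolds with boundary, Pacific J. Math. 306 (2020), 185--201.

\bibitem{Ja} J. L. Jauregui, Penrose-type inequalities with a Euclidean background, Ann. Global Anal. Geom. 54 (2018), 509--527.

\bibitem{JS} D. Jerison and O. Savin, Some remarks on stability of cones for the one-phase free boundary problem, Geom. Funct. Anal. 25 (2015), 1240--1257.

\bibitem{KY} H. Kang and K. Yun, Quantitative estimates for enhancement of the field excited by an emitter due to presence of two closely located spherical inclusions, J. Differential Equations 269 (2020).

\bibitem{KN} D. Kinderlehrer and L. Nirenberg, Regularity in free boundary problems, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) 4 (1977), 373--391.

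\bibitem{LS} J. Lamboley and P. Sicbaldi, Existence and regularity of Faber--Krahn minimizers in a Riemannian manifold, Interfaces Free Bound. 22 (2020), 205--239.

\bibitem{Mi02} P. Miao, Positive mass theorem on manifolds admitting corners along a hypersurface, Adv. Theor. Math. Phys. 6 (2002), 1163--1182.

\bibitem{Mi} P. Miao, Mass, capacitary functions, and the mass-to-capacity ratio, Peking Math. J., arXiv:2207.03467.

\bibitem{Ro} N. Robbins, Zero area singularities in general relativity and inverse mean curvature flow, Classical Quantum Gravity 27 (2010), 025011.

\bibitem{Sc} R. Schoen, Variational theory for the total scalar curvature functional for Riemannian metrics and related topics, Lecture Notes in Math. 1365, Springer, 1989, 120--154.

\bibitem{SY} R. Schoen and S.-T. Yau, On the proof of the positive mass conjecture in general relativity, Comm. Math. Phys. 65 (1979), 45--76.

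\bibitem{We} G. S. Weiss, Partial regularity for a minimum problem with free boundary, J. Geom. Anal. 9 (1999), 317--326.

\end{thebibliography}

\end{document}
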